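\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\Gbb}{\mathbb{G}}
\newcommand{\Bbb}{}\renewcommand{\Bbb}{\mathbb{B}}
\newcommand{\Gbf}{\mathbf{G}}
\newcommand{\Lbf}{\mathbf{L}}
\newcommand{\Tbf}{\mathbf{T}}
\newcommand{\Vbf}{\mathbf{V}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\cf}{\mathfrak{c}}
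\newcommand{\df}{\mathfrak{d}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\SBim}{\mathrm{SBim}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\RG}{\mathrm{R\Gamma}_c}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\uu}{\llbracket u\rrbracket}

\title{Integral local constancy and Ennola duality for unipotent blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $\Gbb$ be a generic reductive group with connected center. Eteve showed that the category of unipotent $\Fl$-representations of $\Gbb(q)$ is an $\ell$-adically locally constant function of $q$. We prove this over $\Zl$, with an explicit radius. When $\ell$ is very good and the Sylow $\ell$-subgroups are abelian, we find the optimal radius: over an unramified extension of $\Zl$, the unipotent blocks depend only on $q$ mod $\ell$ and on the $\ell$-part of $q^d-1$, where $d$ is the order of $q$ mod $\ell$. We also show that, for every $\ell$, Ennola's substitution $q\mapsto -q$ is realized by a derived equivalence. Brou\'e's abelian defect group conjecture follows for all unipotent blocks of $\GU_n(q)$, and for principal blocks at large primes dividing $q+1$.

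\tableofcontents

\section{Introduction}

Fix a prime $\ell$ and a generic reductive group $\Gbb$ with connected center and Weyl group $W$. The letters $q,q'$ denote prime powers not divisible by $\ell$, possibly powers of different primes. Let $B(\Gbb,q)$ be the sum of the unipotent blocks of $\Zl[\Gbb(q)]$. By \cite{BMM}, much of the character theory of these blocks sees $q$ only through the integers
$$d=\text{order of $q$ in }\Fl^\times,\qquad m=v_\ell(q^d-1).$$
One would like to know the same for their module categories, see \cite[Section 6.1]{Rou}.

Prompted by a question of Rouquier, Eteve proved \cite[Theorem 1.2.1]{E} that for each $q$ there is an integer $n_q$ such that $B(\Gbb,q)\otimes\Fl$ and $B(\Gbb,q')\otimes\Fl$ are Morita equivalent whenever $v_\ell(q-q')\geq n_q$. His argument gives no value for $n_q$ and takes place in characteristic $\ell$. We strengthen this theorem in three ways.

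\subsection{The main results}

\subsubsection{Local constancy over $\Zl$}
From now on we set
$$a=v_\ell(|\Gbb(q)|),\qquad n_q=3a+1+\lfloor\log_\ell|W|\rfloor .$$

\begin{thm}\label{thm:A}
If $v_\ell(q-q')\geq n_q$, then $B(\Gbb,q)$ and $B(\Gbb,q')$ are Morita equivalent over $\Zl$. The equivalence matches the tilting representations of \cite{Etilt}, and the mod $\ell$ cohomology complexes of Deligne--Lusztig varieties.
\end{thm}

\subsubsection{The optimal radius}
Let $\sigma$ be the finite order automorphism defining the rational structure of $\Gbb$, and let $|\Gbb|\in\Z[t]$ be the polynomial order. Consider the following condition.
\begin{enumerate}
\item[(Ab)] The prime $\ell$ is odd, very good for the root system and prime to the order of $\sigma$. No cyclotomic polynomial $\Phi_{d\ell^i}$ with $i\geq1$ divides $|\Gbb|$.
\end{enumerate}
Its second sentence is the usual criterion for the Sylow $\ell$-subgroups to be abelian \cite{EM}. The condition holds whenever $\ell\nmid 2|W\rtimes\langle\sigma\rangle|$.

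\begin{thm}\label{thm:B}
Assume (Ab). Suppose that $v_\ell(q'^d-1)=v_\ell(q^d-1)$ and that
\begin{enumerate}
\item $q'\equiv q \bmod \ell$, or
\item $q'\equiv q^{-1}\bmod\ell$ and $\sigma^2=1$.
\end{enumerate}
Then $B(\Gbb,q)$ and $B(\Gbb,q')$ are Morita equivalent over a finite unramified extension of $\Zl$.
\end{thm}

\begin{rque}
The hypothesis on valuations is necessary as soon as $\ell$ divides $|\Gbb(q)|$. Indeed, the largest elementary divisor of the Cartan matrix is $\ell^{rm}$, where $r$ is the multiplicity of $\Phi_d$ in $|\Gbb|$. Thus the exact radius of local constancy is $m+1$. If $\sigma^2=1$ and $d\in\{1,2,3,4,6\}$, the theorem says that the Morita class depends only on $(d,m)$.
\end{rque}

Case (1) does not follow from a continuity argument, because the congruence between the two algebras that such an argument needs is not available. Instead, we join the two Frobenius automorphisms of the Hecke category by an affine line along which the finite tori do not move. This gives a family of algebras. Deligne--Lusztig induction shows that many cyclic $\ell$-subgroups of $\Gbb(q)$ survive in the family, and we prove that such a deformation of an $\ell$-adic group algebra is trivial.

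\subsubsection{Ennola duality}
Let $\Gbb^-$ be the Ennola dual of $\Gbb$, obtained by changing the sign of the coset $W\sigma$. For instance, $\GL_n^-=\GU_n$, and $\Gbb^-=\Gbb$ if $-1\in W$.

\begin{thm}\label{thm:C}
If $v_\ell(q+q')\geq n_q$, there is a $\Zl$-linear equivalence
$$\DD^b(B(\Gbb,q))\cong\DD^b(B(\Gbb^-,q')).$$
\end{thm}

There is no restriction on $\ell$ or on the defect groups. The Brauer trees of $\mathrm{PGL}_2$ show that one cannot expect a Morita equivalence here.

\subsection{Applications to modular representation theory}

Let $\Ocal$ be the ring of integers of a sufficiently large finite extension of $\Ql$.

\begin{thm}\label{thm:D}
The following blocks over $\Ocal$ are derived equivalent to their Brauer correspondents:
\begin{enumerate}
\item every unipotent block of $\GU_n(q)$ with abelian defect groups;
\item the principal block of $\Gbb(q)$, if $\ell\mid q+1$ and $\ell\nmid 2|W\rtimes\langle\sigma\rangle|$.
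\end{enumerate}
\end{thm}

Theorems \ref{thm:A}, \ref{thm:C} and \ref{thm:D} are proved in Section \ref{sec:lc}, and Theorem \ref{thm:B} in Section \ref{sec:opt}.

\subsection{Relation to other work and future directions}

\subsubsection{Dependence on $q$}
Our proofs rest on the description of $B(\Gbb,q)$ as a trace of Soergel bimodules, given in the preprint \cite{E} on the basis of \cite{Efm,Etilt,EJ}. Section \ref{sec:hecke} states what we use.

Instances of Theorem \ref{thm:B} follow from explicit descriptions of blocks, such as \cite{CDR} for cyclic defect groups and \cite{Pui} for $d=1$. The proofs of Donovan's conjecture announced in \cite{O1,O2} give finiteness of the set of Morita classes with bounded defect, whereas we determine values of $q$ that give the same class. For classifying spaces, the dependence on $q$ is described in \cite{BMO}. This controls the thick subcategory generated by the trivial module, but not the abelian category of a block.

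\subsubsection{Brou\'e's conjecture}
For $\GU_n(q)$ at linear primes, Theorem \ref{thm:D}(1) is due to Dudas--Varagnolo--Vasserot \cite{DVV}. The new case is that of unitary primes. Eteve \cite{Ebdm} has recently shown that the endomorphism complexes of certain Deligne--Lusztig varieties attached to roots of the full twist lie in degree $0$, and he announces future applications to Brou\'e's conjecture. We do not use that paper.

\subsubsection{Borrowed ideas}
For the classical Hecke category, conjugation by the half twist was determined by Elias--Hogancamp \cite{EH}; Lemma \ref{lem:half} is the multiplicative version. Proving concentration in degree $0$ by self-duality is an idea from \cite[Lemma 3.3.14]{E}. Lemma \ref{lem:higman} is due to Higman \cite{Hig}, after Maranda. The rigidity of permutation lattices has been applied to blocks by Eisele \cite{Eis}. Studying Deligne--Lusztig complexes modulo perfect complexes goes back to work of Rouquier, see \cite{Rou02}. Lemma \ref{lem:log} is a form of the quasi-logarithm of \cite{BaRi}.

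\subsubsection{What remains open}
We do not prove that the Morita class depends only on $(d,m)$ in general. We cannot compare two primitive $d$-th roots of unity mod $\ell$ that are neither equal nor inverse. Without (Ab), we only have the radius $n_q$. We do not claim that our equivalences are splendid.

\subsection{Notation}

We write $\Gbb=(\Gamma,W\phi)$ as in \cite{BMM}, with root datum $\Gamma=(X,X^\vee,\Phi,\Phi^\vee)$ and $X/\Z\Phi$ torsion-free. Suzuki and Ree groups are excluded. We fix a set $S$ of simple reflections whose roots are permuted by $\phi$. We denote by $w_0$ the longest element and by $\sigma$ the automorphism of $X^\vee$ dual to $\phi$. For $\Gbb^-$, the latter is $\sigma^-=-w_0\sigma$. We put $X^\vee_\ell=X^\vee\otimes\Zl$, and we write $\Gbb(q)=\Gbf^F$.

For $j\geq1$, put $A_j=\Zl[u]/(u^j)$. We often use the following form of Nakayama's lemma.
\begin{enumerate}
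\item[(N)] If $C\in\DD(A_j)$ and $C\otimes^L_{A_j}\Zl$ is a finite free module in degree $0$, then so is $C$.
\end{enumerate}
Indeed, $C$ is an iterated extension of copies of its reduction, so it lies in degree $0$, and lifting a basis gives a map $A_j^r\to C$ whose cone has zero reduction.

\section{Hecke categories}\label{sec:hecke}

\subsection{Soergel bimodules}

Let $A$ be a noetherian flat $\Zl$-algebra; we omit it from the notation when $A=\Zl$. Let $R_A$ be the completion of $A[X^\vee]$ at its augmentation ideal $I_A$. The ring $R$ is the completed group algebra of $X^\vee_\ell$, so $\gamma\in\Zl^\times$ acts on it by $\psi_\gamma(e^\lambda)=e^{\gamma\lambda}$.

The category $\SBim_A$ is generated by the bimodules $\BS(s)=R_A\otimes_{R_A^s}R_A$, $s\in S$, under sums, summands and $*=\otimes_{R_A}$. Let $\Hcal_A=\mathrm{Ind}\,\mathrm{Ch}^b(\SBim_A)$. Let $\Bbb$ be the sum of the Bott--Samelson bimodules of all reduced words. Let $\Delta_s=[\BS(s)\to R]$ be the Rouquier complex, in degrees $0$ and $1$.

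\begin{lem}\label{lem:facts}
\begin{enumerate}
\item The ring $R_A^W$ is a power series ring over $A$, and $R_A$ is finite free over it. The category $\SBim_A$ is $R_A^W$-linear. Morphisms between Bott--Samelson bimodules over $A$ arise from those over $\Zl$ by the flat base change $R^W\to R^W_A$.
\item The category $\Hcal_A$ is rigid and $\Bbb$ is an additive generator of $\SBim_A$. The $\Delta_s$ are invertible and satisfy the braid relations.
\item For $M,N\in\SBim$, the $R^W$-module $\Hom(M,N)$ is a direct summand of the free module $\Hom_{R^W}(M,N)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), see \cite[Theorem 2.6.3, Lemmas 2.6.5, 2.6.7, 2.6.9]{E}. For (2), see \cite[Lemmas 2.4.17, 2.4.22, 2.4.23]{E}. By \cite[Lemmas 2.6.9, 2.6.11]{E}, the formation of $\Hom(M,N)$ commutes with reduction modulo the maximal ideal of $R^W$. So the inclusion in (3) stays injective after this reduction, and it therefore splits.
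\end{proof}

\subsection{Twisted traces}

\begin{defi}
An automorphism $\varphi$ of the $A$-algebra $R_A$ is \emph{admissible} if it preserves $I_A$ and conjugation by $\varphi$ permutes $S$.
\end{defi}

Examples are $\psi_\gamma$, $\sigma$ and $w_0$. Applying $\varphi$ to each tensor factor maps a Bott--Samelson bimodule to that of the permuted word. Letting $\varphi$ act on morphisms by conjugation, we get a monoidal automorphism of $\SBim_A$ and of $\Hcal_A$. (In \cite{E} one restricts scalars, which is the inverse action. The choice is immaterial by Lemma \ref{lem:inverse}.) We set
$$\Ccal_A(\varphi)=\Hcal_A\otimes_{\Hcal_A\otimes_A\Hcal_A^{\mathrm{rev}}}\Hcal_{A,\varphi},\qquad E_A(\varphi)=\End(\tr(\Bbb)).$$
Here $\Hcal_{A,\varphi}$ is $\Hcal_A$ with right action twisted by $\varphi$, the functor $\tr:\Hcal_A\to\Ccal_A(\varphi)$ is the canonical one, and endomorphisms are derived. Put $E^0_A(\varphi)=H^0(E_A(\varphi))$.

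\begin{prop}\label{prop:trace}
\begin{enumerate}
\item The object $\tr(\Bbb)$ is a compact generator of $\Ccal_A(\varphi)$, and $E_A(\varphi)$ has no cohomology in positive degrees.
\item The $A$-module $E^0_A(\varphi)$ is the quotient of $\bigoplus_Z\Hom(Z*\Bbb,\Bbb*\varphi(Z))$, where $Z$ runs over Bott--Samelson bimodules, by the relations
$$[h\circ(f*1)]=[(1*\varphi(f))\circ h]$$
for $f:Z\to Z'$ and $h:Z'*\Bbb\to\Bbb*\varphi(Z)$. The product is given by concatenation, $(g,g')\mapsto(g*1)\circ(1*g')$.
\item If $A=A_j$ and $\varphi$ reduces to $\varphi_0$ modulo $u$, then $\Ccal_{A_j}(\varphi)\otimes_{A_j}\Zl=\Ccal(\varphi_0)$ and $E_{A_j}(\varphi)\otimes^L_{A_j}\Zl=E(\varphi_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Point (1) is \cite[Lemmas 3.2.1, 3.2.2]{E}. The proofs there use only that $\varphi$ is a monoidal automorphism preserving $\SBim_A$.

By \cite[Proposition A.5.1]{E}, $E_A(\varphi)$ is the Hochschild complex of $\SBim_A$ with coefficients in $(Z',Z)\mapsto\Hom(Z'*\Bbb,\Bbb*\varphi(Z))$. Its $H^0$ is the horizontal trace described in (2), see also \cite{GHW}.

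Point (3) holds because $\Hcal_{A_j}=\Hcal\otimes_{\Zl}A_j$, relative tensor products commute with base change, and $\tr(\Bbb)$ is compact.
\end{proof}

Taking $Z=R_A$ gives a ring map $\End(\Bbb)\to E^0_A(\varphi)$, under which $R_A^W$ is central. As $\Bbb$ is an additive generator, $E_A^0(\varphi)$ is a finite $R_A^W$-module. Taking $f\in R_A^W$ in the relations shows that $f-\varphi(f)$ acts by zero.

For an automorphism $\theta$ of $R_A$, let $\af(\theta)$ be the ideal generated by all $f-\theta(f)$. For $e\geq0$, set
$$\kf_e=\ker\big(R\to\Zl[X^\vee/\ell^eX^\vee]\big),\qquad \cf_e=\kf_e\cap R^W .$$
Both ideals are stable under $W$, $\sigma$ and all $\psi_\gamma$, and $R^W/\cf_e$ is finite over $\Zl$. For $\theta\in W\sigma$, we have $\kf_e\subset\af(\psi_\gamma\theta)$ if and only if $\ell^e$ kills $X^\vee_\ell/(\gamma\theta-1)X^\vee_\ell$.

\begin{lem}\label{lem:ann}
Let $\varphi$ be admissible, with $\kf_e\subset\af(w\varphi)$ for all $w\in W$. Then any homomorphism from $R_A^W$ to a reduced commutative ring that kills all $f-\varphi(f)$ also kills $\cf_e$.
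\end{lem}

\begin{proof}
We may assume that the target is an algebraically closed field, and extend the homomorphism to a point $y$ of $R_A$. The points $y$ and $y\circ\varphi$ agree on $R_A^W$, so they are $W$-conjugate. Hence $y$ kills $\af(w\varphi)$ for some $w$, and so it kills $\kf_e$.
\end{proof}

\subsection{\'Etale realization}

Let $J\subset S$ and $x\in W$ be such that $x\sigma$ permutes the simple roots of $J$. Such a pair defines an $F$-stable Levi subgroup $\Lbf$ of $\Gbf$, and every $F$-stable Levi subgroup arises in this way up to $\Gbf^F$-conjugacy. Its center is connected. A superscript $J$ denotes objects attached to the root datum of $\Lbf$.

Convolution with $\Delta_x$ gives a map of $(\Hcal^J,\Hcal^{\sigma(J)})$-bimodules $\Hcal^J_x\to\Hcal$, see \cite[Lemma 3.3.4]{E}. Extend scalars to $A$, twist on the right by an admissible $\varphi$ inducing $\sigma$ on $S$, and take traces. This yields a continuous $A$-linear functor
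\begin{equation}\label{eq:R}
R_{J,x}:\Ccal^J_A(x\varphi)\to\Ccal_A(\varphi),
\end{equation}
compatible with the base change of Proposition \ref{prop:trace}(3).

\begin{thm}[{\cite[Remark 3.2.4, Lemmas 3.2.5, 3.3.16]{E}}]\label{thm:real}
Let $\varphi=\psi_q\sigma$.
\begin{enumerate}
\item There is an equivalence $\Ccal(\varphi)\cong\DD(B(\Gbb,q))$ taking $\tr(\Bbb)$ to a progenerator. In particular, $E(\varphi)$ lies in degree $0$ and is Morita equivalent to $B(\Gbb,q)$.
\item Under these equivalences, $R_{J,x}$ is Deligne--Lusztig induction from $\Lbf^F$ to $\Gbf^F$, up to a shift.
\item For $J=\emptyset$, the algebra $E^\emptyset(x\varphi)=R/\af(x\varphi)$ is identified with $\Zl[\Tbf^{xF}_\ell]$ through the usual surjection $X^\vee\to\Tbf^{xF}_\ell$.
\end{enumerate}
\end{thm}

Point (3) is the torus case of (1), where $R$ acts by monodromy \cite{Efm}.

\begin{lem}\label{lem:central}
Every $\ell$-element $z$ of $Z(\Gbf)^F$ is, as a central element of $B(\Gbb,q)$, the image of $e^\lambda$ for some $\lambda\in(X^\vee)^W$.
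\end{lem}

\begin{proof}
The lattice $(X^\vee)^W$ is the cocharacter lattice of the torus $Z(\Gbf)$. Choose $\lambda$ in it that maps to $z$. By Theorem \ref{thm:real}(2) and (3), $e^\lambda$ and $z$ act in the same way on the cohomology of $\tr(\Delta_x)$ for every $x\in W$. Every irreducible character of $B(\Gbb,q)$ occurs in one of these cohomology groups, so the two central elements are equal.
\end{proof}

\subsection{Two symmetries}

\begin{lem}\label{lem:inverse}
For admissible $\varphi$, we have $E(\varphi)\cong E(\varphi^{-1})$.
\end{lem}

\begin{proof}
Exchanging the two actions on a bimodule is a monoidal equivalence $\Hcal\cong\Hcal^{\mathrm{rev}}$ that commutes with $\varphi$ and preserves $\Bbb$. It identifies the trace of $\Hcal_\varphi$ with that of ${}_\varphi\Hcal$, where the left action is twisted. Finally, $\varphi^{-1}$ is an isomorphism of bimodules ${}_\varphi\Hcal\cong\Hcal_{\varphi^{-1}}$, and it preserves $\Bbb$.
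\end{proof}

\begin{lem}\label{lem:half}
The monoidal automorphism $c=\Delta_{w_0}*(-)*\Delta_{w_0}^{-1}$ of $\Hcal$ is isomorphic to the one induced by $w_0$. Consequently, for admissible $\varphi$ there is an equivalence $\Ccal(w_0\varphi)\cong\Ccal(\varphi)$ taking $\tr(M)$ to $\tr(M*\Delta_{w_0})$.
\end{lem}

\begin{proof}
Let $s\in S$ and $s'=w_0sw_0$. The braid relations give $c(\Delta_s)\cong\Delta_{s'}$. The bimodule $\BS(s)$ is the fiber of the evident map $R\to\Delta_s[1]$. This map generates the module of all homotopy classes of maps $R\to\Delta_s[1]$ over the local ring $\End(R)=R$. The functor $c$ takes generators to generators, and two generators differ by a unit. Hence $c(\BS(s))\cong\BS(s')$, and $c$ preserves $\SBim$.

The functor from $K^b(\SBim)$ to the derived category of $R$-bimodules is monoidal, since Soergel bimodules are projective on each side. It sends $\Delta_s$ to the twisted bimodule $R_s$, hence $\Delta_{w_0}$ to $R_{w_0}$. So for $M\in\SBim$ we have isomorphisms of bimodules
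$$c(M)\cong R_{w_0}\otimes_RM\otimes_RR_{w_0}\cong w_0(M),$$
natural in $M$ and compatible with $*$. The category $\SBim$ is full in bimodules and has discrete mapping spaces in $\Hcal$, so there are no higher coherences to check. By the universal property of $\mathrm{Ind}\,\mathrm{Ch}^b$, the isomorphism extends to $\Hcal$.

It follows that $M\mapsto M*\Delta_{w_0}$ is an isomorphism of bimodules $\Hcal_{w_0\varphi}\cong\Hcal_\varphi$. Taking traces gives the last assertion.
\end{proof}

\section{Local constancy and Ennola duality}\label{sec:lc}

\subsection{An explicit radius}

\begin{prop}\label{prop:approx}
Let $\gamma\in\Zl^\times$ satisfy $v_\ell(\gamma-q)\geq n_q$. Assume that $E^0(\psi_\gamma\sigma)$ is finite free over $\Zl$ and has reduced center. Then there is an isomorphism $E^0(\psi_\gamma\sigma)\cong E^0(\psi_q\sigma)$, compatible modulo $\ell$ with the maps from $\End(\Bbb)$.
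\end{prop}

\begin{proof}
For $\theta\in W\sigma$, the group $X^\vee_\ell/(q\theta-1)X^\vee_\ell$ is the $\ell$-part of a maximal torus of $\Gbb(q)$, so $\ell^a$ kills it. As $v_\ell(\gamma-q)>a$, the maps $\gamma\theta-1$ and $q\theta-1$ have the same image. By Lemma \ref{lem:ann}, $\cf_a$ kills both algebras. Put $n=2a+1$ and $\df=\cf_a+\ell^nR^W$.

We claim that $\psi_\gamma=\psi_q$ on $R/\df R$. Let $\lambda\in X^\vee$ and $y=e^{\ell^a\lambda}$. The polynomial $\prod_{w}(T-w(y))$ has coefficients in $R^W$ and is congruent to $(T-1)^{|W|}$ modulo $\cf_a$. Thus $(y-1)^{|W|}\in\cf_aR$. Put $k=(\gamma-q)/\ell^a$. For $1\leq i<|W|$ we have
$$v_\ell\tbinom{k}{i}\geq v_\ell(k)-v_\ell(i)\geq n.$$
Therefore $y^k=\sum_i\binom ki(y-1)^i\equiv1$ modulo $\df R$. Since $e^{\gamma\lambda}=e^{q\lambda}y^k$, the claim follows.

Hence $\psi_\gamma\sigma$ and $\psi_q\sigma$ act in the same way on $M/\df M$ for every Bott--Samelson bimodule $M$. So they act in the same way on $\Hom_{R^W}(M,N)/\df$, and on $\Hom(M,N)/\df$ by Lemma \ref{lem:facts}(3). The presentation in Proposition \ref{prop:trace}(2) now gives
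$$E^0(\psi_\gamma\sigma)/\ell^n=E^0(\psi_\gamma\sigma)/\df\cong E^0(\psi_q\sigma)/\df=E^0(\psi_q\sigma)/\ell^n,$$
compatibly with $\End(\Bbb)$. We conclude by Lemma \ref{lem:higman}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:real}, the proposition applies to $\gamma=q'$ and gives the Morita equivalence. Modulo $\ell$, it intertwines the two functors $\tr$ on $\SBim$, hence on complexes. So it matches the complexes $\tr(\Delta_w)\otimes^L\Fl$. It also matches the tilting representations $\tr(M)$, $M\in\SBim$, since projective modules lift uniquely.
\end{proof}

\subsection{Ennola duality}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $\psi_{-q}\sigma^-=w_0\psi_q\sigma$. Lemma \ref{lem:half} and Theorem \ref{thm:real} give
$$\Ccal(\psi_{-q}\sigma^-)\cong\DD(B(\Gbb,q)).$$
The image $T=\tr(\Bbb*\Delta_{w_0})$ of the compact generator is a perfect complex that generates, and its derived endomorphism algebra is $E=E(\psi_{-q}\sigma^-)$.

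As $B(\Gbb,q)$ is a symmetric algebra, $E$ is a perfect complex of $\Zl$-modules isomorphic to its dual. It has no cohomology in positive degrees, by Proposition \ref{prop:trace}(1). So $E$ is a finite free module in degree $0$, and $T$ is a tilting complex. In particular, $E$ is derived equivalent to $B(\Gbb,q)$, and its center is that of $B(\Gbb,q)$, which is reduced.

Since $|\Gbb^-|(t)=\pm|\Gbb|(-t)$ and $v_\ell(q+q')>a$, we have $v_\ell(|\Gbb^-(q')|)=a$. Proposition \ref{prop:approx} thus applies to $\Gbb^-$, $q'$ and $\gamma=-q$. It shows that $E$ is Morita equivalent to $B(\Gbb^-,q')$.
\end{proof}

\subsection{Brou\'e's conjecture}

\begin{proof}[Proof of Theorem \ref{thm:D}]
By Dirichlet's theorem, we can choose a prime $q'$ as close to $-q$ in $\Zl$ as we wish. Theorem \ref{thm:C} then matches the unipotent blocks of $\Gbb(q)$ and $\Gbb^-(q')$ by derived equivalences. Matched blocks have defect groups of the same order, as this order is the largest elementary divisor of the Cartan matrix.

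(1) If $\ell=2$, the defect groups are abelian only for $n=1$, which is trivial. Let $\ell$ be odd. Let $e$ be the order of $-q$ mod $\ell$, and put $k=v_\ell((-q)^e-1)=v_\ell(q'^e-1)$. By \cite{FS}, a unipotent block of $\GU_n(q)$ or of $\GL_n(q')$ has an $e$-weight $r$, and its defect groups have order $\ell^{kr}(r!)_\ell$. They are abelian exactly when $r<\ell$. In that case, their normalizer is the product of a wreath product and a group of the same type of rank $n-er$, and the Brauer correspondent is Morita equivalent to
$$\Ocal[(\Z/\ell^k\rtimes\Z/e)\wr\mathfrak S_r].$$
The order of the defect groups is strictly increasing in $r$, so matched blocks have the same weight. The blocks of $\GL_n(q')$ with abelian defect groups are derived equivalent to their Brauer correspondents \cite[Theorem 7.20]{CR}. Point (1) follows.

(2) Here $\ell\mid q'-1$. The unipotent blocks of $\Gbb^-(q')$ correspond to unipotent cuspidal pairs $(\Lbf,\chi)$, with defect group $Z(\Lbf)^F_\ell$ \cite[Theorem 5.24]{BMM}. Only the principal block has maximal defect, so the two principal blocks are matched.

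For $q'$ close to $-q$, the maps $qw_0\sigma-1$ and $q'\sigma^--1$ have the same kernel $D$ on $X^\vee\otimes\Ql/\Zl$. Thus $D$ is a Sylow $\ell$-subgroup of both groups. In both, its centralizer is a maximal torus and its automizer is $C_W(w_0\sigma)$. So both Brauer correspondents are isomorphic to $\Ocal[D\rtimes C_W(w_0\sigma)]$. By Puig's theorem \cite{Pui}, see also \cite[Theorem 23.12]{CE}, the principal block of $\Gbb^-(q')$ is Morita equivalent to this algebra.
\end{proof}

\section{The optimal radius}\label{sec:opt}

In this section we assume (Ab). Until the last paragraph, we also assume that $q'\equiv q\bmod\ell$ and $v_\ell(q'^d-1)=m$. In particular $q'\equiv q\bmod\ell^m$, since both are congruent modulo $\ell^m$ to the same root of unity $\zeta\in\Zl$.

\subsection{Test subgroups}

\begin{lem}\label{lem:tori}
Let $\theta\in W\sigma$ and let $Y\subset X^\vee_\ell$ be a $\theta$-stable submodule. Then $Y/(q\theta-1)Y$ is a free $\Z/\ell^m$-module. Hence the same holds for $\Tbf^F_\ell$, for every $F$-stable torus $\Tbf\subset\Gbf$.
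\end{lem}

\begin{proof}
The characteristic polynomial of $\theta$ divides $|\Gbb|$. So its minimal polynomial is a product of distinct $\Phi_k$, with $k\neq d\ell^i$ for $i\geq1$. Modulo $\ell$, such a product has $\zeta^{-1}$ as a root of multiplicity at most one. Thus $Y=\ker(\theta-\zeta^{-1})\oplus Y'$, with $q\theta-1$ invertible on $Y'$. On the first summand, $q\theta-1$ is the scalar $q\zeta^{-1}-1$, which has valuation $m$.
\end{proof}

\begin{defi}
A \emph{test subgroup} of $\Gbf^F$ is a cyclic subgroup of order $\ell^m$ whose nontrivial elements all have the same centralizer in $\Gbf$, this centralizer being a Levi subgroup.
\end{defi}

\begin{lem}\label{lem:test}
For $g\in\Gbf^F$, every $\ell$-element of $C_{\Gbf^F}(g)$ lies in the subgroup generated by the test subgroups that centralize $g$.
\end{lem}

\begin{proof}
Let $t\in C_{\Gbf^F}(g)$ have order $\ell^k$ with $k\geq1$. We argue by induction on $k$. As $t$ lies in an $F$-stable maximal torus, $k\leq m$. Put $s_1=t^{\ell^{k-1}}$ and $\Lbf=C_\Gbf(s_1)$. Since $\ell$ is very good, $\Lbf$ is connected and is a Levi subgroup \cite[Proposition 13.16]{CE}. Its center is a torus. By Lemma \ref{lem:tori}, there is $s\in Z(\Lbf)^F$ of order $\ell^m$ with $s^{\ell^{m-1}}=s_1$.

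Every $s'\neq1$ in $\langle s\rangle$ satisfies $\Lbf\subset C_\Gbf(s')\subset C_\Gbf(s_1)=\Lbf$. So $\langle s\rangle$ is a test subgroup, and it centralizes $g,t\in\Lbf$. The element $ts^{-\ell^{m-k}}$ centralizes $g$ and has order dividing $\ell^{k-1}$, so induction applies.
\end{proof}

\subsection{Interpolating the Frobenius}

\begin{lem}\label{lem:log}
The surjection $I\to I/I^2=X^\vee_\ell$ has a section that is equivariant for $W$ and $\sigma$.
\end{lem}

\begin{proof}
It is enough to find a $W$-equivariant section and to average it over $\langle\sigma\rangle$. As $\ell$ is very good, $X^\vee_\ell$ is the direct sum of $(X^\vee_\ell)^W$ and of the submodules $Y$ spanned by the irreducible components of $\Phi^\vee$. On the first summand, send each vector $\lambda$ of a basis to $e^\lambda-1$.

On $Y$, there are a $W$-invariant $\Zl$-valued form, a finite $W$-stable set $\Omega\subset Y$ and a unit $c$ such that $\sum_{\mu\in\Omega}(\lambda,\mu)\mu=c\lambda$ for all $\lambda$:
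\begin{enumerate}
\item in type $A$, take the images of the coordinate vectors, with $c=1$;
\item in types $B,C,D$, take the coordinate vectors and their negatives, with $c=2$;
\item in exceptional types, take the coroots, with $c=2h^\vee\in\{8,18,24,36,60\}$.
\end{enumerate}
Then $\lambda\mapsto c^{-1}\sum_\mu(\lambda,\mu)(e^\mu-1)$ is the required section on $Y$.
\end{proof}

Let $V\subset I$ be the image of such a section, so that $R=\Zl\llbracket V\rrbracket$. Put
$$t_u=(1-u)q+uq',\qquad A=\Zl[u,t_u^{-1}].$$
Define a continuous $A$-algebra endomorphism $\eta$ of $R_A=A\llbracket V\rrbracket$ by
$$\eta(y)=(1-u)\psi_q(y)+u\,\psi_{q'}(y)\qquad(y\in V).$$
It commutes with $W$ and $\sigma$. It is invertible, since it acts on $I_A/I_A^2$ by $t_u$. So $\varphi_u=\eta\sigma$ is admissible. It specializes to $\psi_q\sigma$ at $u=0$ and to $\psi_{q'}\sigma$ at $u=1$. We use the same notation over $A_j$ and over $\Zl\uu$.

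\begin{lem}\label{lem:constant}
For $\theta\in W\sigma$, we have $\af(\theta\eta)=\af(\theta\psi_q)R\uu$ in $R\uu$. In particular, $\kf_m\subset\af(\theta\eta)$.
\end{lem}

\begin{proof}
The ideal $\af(\theta\eta)$ is generated by the elements
$$y-\theta\eta(y)=\big(y-\theta\psi_q(y)\big)-u\,\theta\big(\psi_{q'}(y)-\psi_q(y)\big),\qquad y\in V.$$
Since $q\equiv q'\bmod\ell^m$, we have $\theta(\psi_{q'}(y)-\psi_q(y))\in\kf_m$. By Lemma \ref{lem:tori}, $\kf_m\subset\af(\theta\psi_q)$. So these elements lie in $\af(\theta\psi_q)R\uu$, and they generate it by Nakayama's lemma.
\end{proof}

\subsection{Formal triviality}

Put $E=E(\psi_q\sigma)$ and $B=B(\Gbb,q)$. By Theorem \ref{thm:real}(1), Proposition \ref{prop:trace}(3) and (N), the algebra $E_{A_j}(\varphi_u)$ lies in degree $0$ and is free over $A_j$. Hence
$$\Ecal=\varprojlim_jE_{A_j}(\varphi_u)$$
is finite free over $\Zl\uu$, with $\Ecal/u=E$. Lift to $\Ecal$ the progenerator that realizes the Morita equivalence with $B$. Its endomorphisms give an algebra $\Bcal$, finite free over $\Zl\uu$ and Morita equivalent to $\Ecal$, with $\Bcal/u=B$.

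For a Levi subgroup $\Lbf$ attached to $(J,x)$, the same construction applied to $x\varphi_u$ gives a lift $\Bcal_\Lbf$ of the sum $B_\Lbf$ of the unipotent blocks of $\Zl[\Lbf^F]$.

\begin{lem}\label{lem:centrallift}
The ideal $\cf_m$ kills $\Ecal$. If $Q\subset Z(\Lbf)^F$ is cyclic of order $\ell^m$, then $Q\to B_\Lbf^\times$ lifts to $\Bcal_\Lbf^\times$.
\end{lem}

\begin{proof}
The center of $\Ecal$ is reduced. Indeed, dividing a nonzero central nilpotent element by a maximal power of $u$ would produce one in $E$. Lemmas \ref{lem:ann} and \ref{lem:constant} then show that $\cf_m$ kills $\Ecal$.

In the same way, $\kf_m\cap R^{W_J}$ kills $\Bcal_\Lbf$. By Lemma \ref{lem:central} for $\Lbf$, a generator of $Q$ is the image of some $e^\lambda$ with $\lambda\in(X^\vee)^{W_J}$. Since $e^{\ell^m\lambda}-1\in\kf_m\cap R^{W_J}$, the image of $e^\lambda$ in $\Bcal_\Lbf$ is a lift of order dividing $\ell^m$.
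\end{proof}

\begin{prop}\label{prop:formal}
There is an isomorphism of $\Zl\uu$-algebras $\Ecal\cong E\uu$.
\end{prop}

\begin{proof}
Since projective modules lift uniquely, it suffices to prove that $\Bcal\cong B\uu$. By Proposition \ref{prop:rigid} and Lemma \ref{lem:test}, it is enough to lift $Q\to B^\times$ to $(\Bcal/u^j)^\times$, for every $j$ and every test subgroup $Q$.

Let $\Lbf$ be the common centralizer of the nontrivial elements of $Q$. After conjugating, it is attached to a pair $(J,x)$. The functor \eqref{eq:R} for $A_j$ and $\varphi_u$ is given by a complex of $(\Bcal/u^j,\Bcal_\Lbf/u^j)$-bimodules. Restrict it along the lift of $Q$ given by Lemma \ref{lem:centrallift}. We obtain $\mathcal X\in\DD((\Bcal/u^j)[Q])$.

By Theorem \ref{thm:real}(2), the reduction of $\mathcal X$ modulo $u$ is, up to a shift, $\RG(Y,\Zl)b_\Lbf$. Here
$$Y=\{g\in\Gbf\mid g^{-1}F(g)\in F(\Vbf)\},$$
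where $\Vbf$ is the unipotent radical of a parabolic subgroup with Levi factor $\Lbf$, and $b_\Lbf$ is the unit of $B_\Lbf$. (The variety $Y$ is a torsor under the affine space $\Vbf\cap F(\Vbf)$ over the usual Deligne--Lusztig variety.) If $b$ is the unit of $B$, then $\RG(Y,\Zl)b_\Lbf=b\,\RG(Y,\Zl)$ by \cite[Th\'eor\`eme 11.4]{BR}.

The group $\Gbf^F\times Q$ acts on $Y$ by $(h,s)g=hgs^{-1}$, and preserves the closed subset $\Gbf^F$. We claim that the action on $Y\setminus\Gbf^F$ is free. Suppose $hgs^{-1}=g$ with $(h,s)\neq1$. Then $s\neq1$ and
$$g^{-1}hg=s=F(g)^{-1}hF(g).$$
So $g^{-1}F(g)$ centralizes $s$. It therefore lies in $\Lbf\cap F(\Vbf)=1$, and $g\in\Gbf^F$, as claimed.

By \cite[Proposition 3.5]{DL}, the complex $\RG(Y\setminus\Gbf^F,\Zl)$ is thus perfect over $\Zl[\Gbf^F\times Q]$. So restriction to $\Gbf^F$ gives a map $b\,\RG(Y,\Zl)\to B$ in $\DD(B[Q])$ with perfect cone. Lemma \ref{lem:stable}, applied to a shift of $\mathcal X$, provides the lift of $Q$.
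\end{proof}

\subsection{Algebraization}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $E'=E(\psi_{q'}\sigma)$ and $n=2a+1$. We have $A/\ell^n=(\Z/\ell^n)[u]$, because $t_u\equiv q\bmod\ell$. Consider
$$\mathcal F=E^0_A(\varphi_u)/(\ell^n,\cf_m).$$
This algebra is finite over $(\Z/\ell^n)[u]$, since $E^0_A(\varphi_u)$ is finite over $R_A^W$ and $R^W/(\ell^n,\cf_m)$ is a finite ring.

By Lemma \ref{lem:facts}(1) and Proposition \ref{prop:trace}(2), $E^0_A(\varphi_u)/u^j=\Ecal/u^j$. Lemma \ref{lem:centrallift} and Proposition \ref{prop:formal} then identify the $u$-adic completion of $\mathcal F$ with $(E/\ell^n)\uu$. The substitution $u\mapsto1-u$ exchanges $q$ and $q'$. So the $(u-1)$-adic completion of $\mathcal F$ is $(E'/\ell^n)\llbracket u-1\rrbracket$.

Let $\mathbb A=\mathrm{Spec}\,(\Z/\ell^n)[u]$. By Artin approximation \cite[Theorem 1.12]{Art}, there is an \'etale neighborhood $U\to\mathbb A$ of the point $u=0$ over which $\mathcal F$ is isomorphic to the constant algebra $E\otimes\Ocal_U$. Likewise, there is an \'etale neighborhood $U'$ of $u=1$ over which it is isomorphic to $E'\otimes\Ocal_{U'}$.

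As $\mathbb A$ is irreducible and \'etale maps are open, $U\times_{\mathbb A}U'$ is nonempty. It is smooth over $\Z/\ell^n$, so it has a point in $\Lambda/\ell^n$ for some finite unramified extension $\Lambda$ of $\Zl$. Therefore $E\otimes\Lambda/\ell^n\cong E'\otimes\Lambda/\ell^n$. Lemma \ref{lem:higman} gives $E\otimes\Lambda\cong E'\otimes\Lambda$, which proves case (1).

In case (2), Lemma \ref{lem:inverse} gives $E(\psi_{q^{-1}}\sigma)\cong E(\psi_q\sigma)$. This algebra is therefore finite free with reduced center. Let $q''$ be a prime sufficiently close to $q^{-1}$ in $\Zl$. Proposition \ref{prop:approx}, applied to $q''$ and $\gamma=q^{-1}$, gives $E(\psi_{q''}\sigma)\cong E(\psi_q\sigma)$. Case (1) applies to the pair $(q'',q')$ and finishes the proof.
\end{proof}

\appendix

\section{Deformations of group algebras}

Let $H$ be a finite group, $b$ a central idempotent of $\Zl[H]$, and $B=\Zl[H]b$. We write $\rho:H\to B^\times$ for the natural map.

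\subsection{Congruent orders}

\begin{lem}[\cite{Hig}]\label{lem:higman}
Let $\Lambda$ be a finite unramified extension of $\Zl$, let $a=v_\ell(|H|)$ and let $n>2a$. Let $E,E'$ be finite free $\Lambda$-algebras, with $E$ Morita equivalent to $B\otimes\Lambda$. Then every isomorphism $E/\ell^n\cong E'/\ell^n$ agrees modulo $\ell$ with an isomorphism $E\cong E'$.
\end{lem}

\begin{proof}
Hochschild cohomology is Morita invariant, and for $B\otimes\Lambda$ it is group cohomology of $H$. So $\ell^a$ kills $\mathrm{HH}^2(E,M)$ for every bimodule $M$.

Identify $E'$ with $E$ as a module so that the two products satisfy $\mu'=\mu+\ell^nc$. Associativity says that $c$ is a Hochschild $2$-cocycle modulo $\ell^n$. Hence $\ell^ac\equiv\delta f\bmod\ell^n$ for some linear map $f$. Transporting $\mu'$ along $1\pm\ell^{n-a}f$, with the appropriate sign, makes it congruent to $\mu$ modulo $\ell^{2(n-a)}$. Since $2(n-a)>n$, we can iterate, and the corrections converge.
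\end{proof}

\subsection{Rigidity from cyclic subgroups}

\begin{prop}\label{prop:rigid}
Let $\mathcal Q$ be a set of cyclic subgroups of $H$. Assume that for each $g\in H$, the members of $\mathcal Q$ contained in $C_H(g)$ generate a group containing all $\ell$-elements of $C_H(g)$. Let $\Bcal$ be a finite free $\Zl\uu$-algebra with $\Bcal/u=B$. If $\rho|_Q$ lifts to $(\Bcal/u^j)^\times$ for all $Q\in\mathcal Q$ and all $j$, then $\Bcal\cong B\uu$.
\end{prop}

\begin{proof}
Let $H$ act on $B$ by conjugation. Then $B$ is a direct summand of the permutation module $\Zl[H]$. So $H^1(Q,B)=0$ for every subgroup $Q$. By Shapiro's lemma,
$$H^2(H,\Zl[H])=\bigoplus_gH^2(C_H(g),\Zl)=\bigoplus_g\Hom(C_H(g),\Ql/\Zl),$$
where $g$ runs over representatives of the conjugacy classes. For $Q\subset C_H(g)$, the restriction to $Q$ of the $g$-component of a class is obtained by restricting the class to $Q$ and taking the coefficient of $g$. By the hypothesis on $\mathcal Q$, the map
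\begin{equation}\label{eq:detect}
H^2(H,B)\to\prod_{Q\in\mathcal Q}H^2(Q,B)
\end{equation}
is therefore injective.

Suppose that $\rho$ has been lifted to $\rho_j:H\to(\Bcal/u^j)^\times$. The obstruction to lifting $\rho_j$ modulo $u^{j+1}$ is a class $o\in H^2(H,B)$. Let $Q\in\mathcal Q$, and let $\tau:Q\to(\Bcal/u^{j+1})^\times$ lift $\rho|_Q$. Since $H^1(Q,B)=0$, any two lifts of $\rho|_Q$ modulo $u^j$ are conjugate under $1+u\Bcal$, by induction on $j$. So a conjugate of $\tau$ lifts $\rho_j|_Q$, and $o|_Q=0$. By \eqref{eq:detect}, $o=0$.

In the limit we obtain a map $\Zl\uu[H]\to\Bcal$. It sends $1-b$ to an idempotent in $u\Bcal$, hence to $0$. The resulting map $B\uu\to\Bcal$ of finite free modules is the identity modulo $u$, so it is an isomorphism.
\end{proof}

\subsection{Lifting modulo perfect complexes}

Let $Q\subset H$ be cyclic. We write $B_Q$ for $B$ viewed as a left $B[Q]$-module, with $Q$ acting by right multiplication.

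\begin{lem}\label{lem:stable}
Let $\Bcal_j$ be a finite free $A_j$-algebra with $\Bcal_j/u=B$, and let $\mathcal X\in\DD(\Bcal_j[Q])$. Assume that $X=\mathcal X\otimes^L_{A_j}\Zl$ admits a map to $B_Q$ in $\DD(B[Q])$ with perfect cone. Then $\rho|_Q$ lifts to $\Bcal_j^\times$.
\end{lem}

\begin{proof}
The complex $\mathcal X$ is an iterated extension of copies of $X$, so its cohomology is bounded and finitely generated. Choose a bounded above resolution $\mathcal P^\bullet$ of $\mathcal X$ by finite projective $\Bcal_j[Q]$-modules. Then $P^\bullet=\mathcal P^\bullet/u$ resolves $X$.

Fix an even integer $i\ll0$. The module $N=\mathrm{coker}(P^{i-1}\to P^i)$ embeds in $P^{i+1}$, so it is free over $\Zl$. Applying (N) to the truncated complex $\mathcal P^{\leq i}$ shows that $\mathcal N=\mathrm{coker}(\mathcal P^{i-1}\to\mathcal P^i)$ is free over $A_j$ and lifts $N$.

Since the cone of $X\to B_Q$ is perfect, $X$ and $B_Q$ have projective resolutions that agree in low degrees. So up to projective summands, $N$ is the $(-i)$-th syzygy of $B_Q$. As $Q$ is cyclic, there is an exact sequence
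$$0\to B_Q\to B[Q]\to B[Q]\to B_Q\to0.$$
Since $i$ is even, we get $N\oplus P_1\cong B_Q\oplus P_2$ for some finite projective $B[Q]$-modules $P_1,P_2$.

Lift these to projective modules $\mathcal P_1,\mathcal P_2$, and lift the inclusion $P_2\to N\oplus P_1$ to a map $\mathcal P_2\to\mathcal N\oplus\mathcal P_1$. By (N), its cokernel $\mathcal M$ is free over $A_j$ and lifts $B_Q$. A lift of $1\in B_Q$ identifies $\mathcal M$ with $\Bcal_j$ as a left module. The action of $Q$ on $\mathcal M$ is then right multiplication through a homomorphism $Q\to\Bcal_j^\times$ that lifts $\rho|_Q$.
\end{proof}

\end{document}
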